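\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}

\begin{document}

\title[Planar networks, Grassmannians and harmonic functions]{Planar networks, non-negative Grassmannians and harmonic functions of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to an additive constant, how many harmonic functions of polynomial growth a planar random environment can carry. Let $G$ be a random map of the plane with positive transition probabilities on its edges, and assume that $G$ is a local limit of finite planar networks. We prove that the harmonic functions of growth $O(r^d)$ almost surely form a space of dimension at most $2\lfloor 2d\rfloor+2$. We assume neither reversibility nor uniform ellipticity, and impose no condition on moments, degrees or volume growth. For every $d>0$ we construct an environment where the dimension is at least $2\lceil 2d\rceil-1$. Thus the analogue of Yau's finite dimensionality conjecture holds in this class, while the Euclidean bound $2d+1$ fails by a factor which is asymptotically exactly two. The proof assigns to a neighbourhood of a vertex a triangle in the non-negative Grassmannian $\mathrm{Gr}_{\geq0}(2,4)$ and shows that different neighbourhoods give triangles with disjoint projections to a two-dimensional sphere.
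\end{abstract}

\maketitle

MSC2020: 31C20, 60K37, 14M15, 05C10

Key words: harmonic functions, planar networks, random environment, total positivity.

\tableofcontents

\section{Introduction}

Yau \cite{Y} conjectured that on a complete manifold of non-negative Ricci curvature the harmonic functions of growth $O(r^d)$ form a finite dimensional space $\cH^d$, and asked whether its dimension is at most the Euclidean one. The conjecture was proved by Colding and Minicozzi \cite{CM}. The Euclidean bound, which in the plane is $2\lfloor d\rfloor+1$, holds for surfaces \cite{LiT}, and a counterexample in dimension three is given in the recent preprint \cite{O}. The method of \cite{CM} rests on volume doubling and the Poincar\'e inequality. It was carried over to groups of polynomial growth in \cite{Kl} and to planar graphs of non-negative curvature in \cite{HJL}, \cite{HJ}.

The study of these questions in random environments was begun by Benjamini, Duminil-Copin, Kozma and Yadin \cite{BDKY}. They proved finite dimensionality under large scale versions of the same two hypotheses, and asked whether it holds on the uniform infinite planar quadrangulation, which their theorem does not cover. Sharper results are known where homogenisation is available. The dimension is the Euclidean one on supercritical percolation clusters \cite{AD}, and first order Liouville theorems hold under moment conditions on the conductances \cite{BFO}, \cite{N}. With no ellipticity assumption even $\Z^2$ behaves differently: it can carry a non-constant stationary harmonic function \cite{BR}.

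In this paper we answer both of Yau's questions for planar environments, by which we mean random maps of the plane, with arbitrary positive transition probabilities, that are local limits of finite planar networks. We show that almost surely
\[
\dim\cH^d\leq 2\lfloor 2d\rfloor+2\qquad\text{for all } d\geq0,
\]
and that for each $d>0$ some reversible planar environment has $\dim\cH^d\geq 2\lceil 2d\rceil-1$. The largest possible dimension is therefore $4d+O(1)$, and the two bounds differ by one unless $2d$ is an integer. The upper bound applies, for instance, to every stationary nearest neighbour environment on $\Z^2$ with positive transition probabilities. We do not know whether the factor two is needed on $\Z^2$ itself.

In this generality there is no Poincar\'e inequality and no estimate of crossing probabilities. We use total positivity in their place. That the boundary measurements of a planar network have non-negative minors goes back to \cite{CIM} and \cite{F}, and Lam \cite{L1} used the Temperley bijection \cite{KPW} to view them as points of the non-negative Grassmannian. We attach such points to small slits in the interior of a network, and prove a quadratic inequality between the points of two disjoint slits. Its proof is a path switching argument of the kind used for double dimers in \cite{L2}. The inequality forces certain spherical triangles to be disjoint. Their areas are controlled by ratios of arm probabilities in the random spanning forest, and these ratios in turn control the growth of harmonic functions. The resulting packing inequality extends the trifurcation count of Burton and Keane \cite{BK} from three arms to any odd number of arms. On lattices, quadratic growth of the arm exponents of spanning trees was derived from crossing estimates in \cite{ABNW}.

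Three further ideas in the proof have close relatives in the literature. The triangles lie in a quadric of signature $(2,2)$, as the faces of a t-embedding and its origami map do in \cite{CLR}. The projection of mutually positive planes by a totally positive matrix is the one defining the loop amplituhedron \cite{AT}. The random weights in Section~\ref{sec:packing} are a form of the exponential shifts of \cite{MPX}.

\subsection{Organisation of the paper}

In Section~\ref{sec:background} we fix the terminology and state the known theorems that we use.

In Section~\ref{sec:slits} we construct the point of the Grassmannian attached to a slit and prove the exchange inequality.

In Section~\ref{sec:arms} we compare its Pl\"ucker coordinates with arm probabilities.

In Section~\ref{sec:packing} we prove the packing inequality for finite networks.

In Section~\ref{sec:main} we deduce the upper bound, Theorem~\ref{main}.

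In Section~\ref{sec:sharp} we construct the examples which give the lower bound, Theorem~\ref{sharp}.

In Section~\ref{sec:app} we apply the upper bound to stationary environments and unimodular maps.

\section{Planar networks}\label{sec:background}

\subsection{Planar environments}

Graphs may have loops and multiple edges. Each edge gives two oriented edges, and an oriented edge $e$ goes from $e^-$ to $e^+$.

\begin{definition}
A \emph{network} is a connected locally finite graph with numbers $P(e)>0$ on the oriented edges such that $\sum_{e^-=v}P(e)=1$ for each vertex $v$. A function $u$ is \emph{harmonic} at $v$ if $u(v)=\sum_{e^-=v}P(e)u(e^+)$. A \emph{plane network} is a network embedded in $\R^2$ so that every compact set meets finitely many edges and every face is bounded.
\end{definition}

A plane network has one end: the removal of finitely many vertices leaves exactly one infinite component, and its complement is finite. We write $B_r(o)$ for the ball in the graph metric, and $\cH^d$ for the space of everywhere harmonic functions with $\max_{B_r(o)}|u|=O(r^d)$. This space does not depend on $o$.

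\begin{definition}
A \emph{planar environment} is a random rooted plane network $(G,o)$ which is the local weak limit \cite{BS} of finite, possibly random, networks embedded in the sphere and rooted at a uniform vertex.
\end{definition}

Local weak limits, with or without extra marks on the vertices, are unimodular \cite{AL}. That is, $\mathbb E\sum_xf(o,x)=\mathbb E\sum_xf(x,o)$ for every non-negative invariant function $f$. This identity is called the mass transport principle.

\begin{theorem}\cite{KPR}, \cite{LT}\label{separators}
There is an absolute constant $C$ such that the following holds for every finite planar graph with $N$ vertices and every $R\geq1$.
\begin{itemize}
\item One can remove at most $CN/R$ vertices so that any two vertices in the same remaining component are at distance at most $R$ in the original graph.
\item One can remove at most $CN/R$ vertices so that each remaining component has at most $R^2$ vertices.
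\end{itemize}
\end{theorem}

\subsection{Circular networks and total positivity}

\begin{definition}
A \emph{circular network} $\cN$ is a finite graph embedded in a disk, with boundary vertices $b_1,\dots,b_w$ in this order on the circle and a connected set $\Omega$ of interior vertices. Every edge has an end in $\Omega$, every $b_i$ has a neighbour in $\Omega$, and probabilities $P(e)$ are given for $e^-\in\Omega$. The face adjacent to the arc of the circle from $b_i$ to $b_{i+1}$ is the \emph{gap} $i$.
\end{definition}

Harmonic functions on $\cN$ are required to be harmonic on $\Omega$ only. For a set $\beta$ of boundary vertices let $h_\beta$ be the harmonic function equal to $1$ on $\beta$ and to $0$ on the rest of the boundary $\partial\cN$.

A \emph{forest} is a choice of an outgoing edge at each interior vertex which creates no oriented cycle. Following the chosen edges from a vertex leads to a boundary vertex, its \emph{root}. The weight of a forest is the product of the $P(e)$. We denote by $Z$ the total weight of all forests and by $\mathbf P$ the probability measure proportional to the weight. The Laplacian is $(\Delta u)(v)=\sum_{e^-=v}P(e)(u(v)-u(e^+))$. The all minors matrix tree theorem holds in any finite weighted oriented graph and reads as follows.

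\begin{theorem}\cite{Ch}\label{chaiken}
Let $\beta_0,\dots,\beta_k,a_1,\dots,a_k$ be distinct vertices. Delete from $\Delta$ the rows $\beta_0,\dots,\beta_k$ and the columns $\beta_0,a_1,\dots,a_k$. Up to a sign which depends only on the numbering of the vertices, the determinant equals $\sum_F\operatorname{sgn}(s_F)\operatorname{wt}(F)$. The sum is over the forests with roots $\beta_0,\dots,\beta_k$ in which $a_i$ has root $\beta_{s_F(i)}$ for a permutation $s_F$ of $\{1,\dots,k\}$.
\end{theorem}

In particular $Z=\det\Delta_{\Omega\Omega}$. For disjoint sets $\beta_1,\dots,\beta_k\subset\partial\cN$ and $a_1,\dots,a_k\in\Omega$, Cramer's rule gives
\begin{equation}\label{eq:minor}
|\det(h_{\beta_j}(a_i))|\leq\mathbf P(\text{each $\beta_j$ contains the root of exactly one $a_i$}).
\end{equation}

\begin{theorem}\cite{GK}\label{gk}
If a real $k\times w$ matrix of rank $k$ has non-negative maximal minors, then every vector in its row space changes sign at most $k-1$ times.
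\end{theorem}

Two $k$-element subsets $I,I'$ of $\{1,\dots,w\}$ \emph{cross} if there are $a,b,c,d$ in cyclic order with $a,c\in I\setminus I'$ and $b,d\in I'\setminus I$. Sets which do not cross are also called weakly separated.

\begin{theorem}\cite{OPS}\label{ops}
A family of $k$-element subsets of $\{1,\dots,w\}$, no two of which cross, has at most $k(w-k)+1$ members.
\end{theorem}

\section{Slits and Grassmannian}\label{sec:slits}

In this section we cut a circular network along a small tree and obtain a point of the non-negative Grassmannian. We then compare the points given by two disjoint trees.

\subsection{Pl\"ucker coordinates of a slit}

The \emph{radial graph} $Q$ of an embedded graph has the vertices and the faces as its nodes, and one edge for each corner, joining the vertex of that corner to its face. The faces of $Q$ in a plane network correspond to the edges of the network, and we call them \emph{squares}.

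\begin{definition}
A \emph{slit} is a finite subtree $\sigma$ of $Q$ with $|\sigma|\geq1$ edges, none of whose nodes is a boundary vertex or a gap. Cutting the surface along $\sigma$ opens a hole and splits each node of degree $r$ in $\sigma$ into $r$ \emph{sectors}. The sectors of vertices are the \emph{sources}. We denote the cut graph by $\cN_\sigma$, or by $G_\sigma$ for a plane network $G$. Its edges keep their weights $P(e)$.
\end{definition}

There are $|\sigma|$ sources, and we number them cyclically around the hole. A source $c$ defines the linear functional $\ell_c(u)=\sum_{e^-=c}P(e)u(e^+)$ on functions on the uncut graph. If $u$ is harmonic, then the sum of the $\ell_c(u)$ over the sectors of a vertex $v$ equals $u(v)$.

\begin{example}\label{star}
Let $\sigma$ be a star centred at a face. Then no vertex is split, the sources are $|\sigma|$ vertices of this face, and on harmonic functions the $\ell_c$ are the evaluations at these vertices.
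\end{example}

Let $k=|\sigma|$, and let $\beta=(\beta_1,\dots,\beta_k)$ be disjoint non-empty cyclic intervals of boundary vertices, listed in cyclic order. Define $p_\sigma(\beta)$ as $Z^{-1}$ times the total weight of the forests of $\cN_\sigma$ in which each $\beta_j$ contains the root of exactly one source.

\begin{lemma}\label{positive}
If $k$ is odd, then $\det(\ell_{c_i}(h_{\beta_j}))=\pm p_\sigma(\beta)$, with a sign independent of $\beta$.
\end{lemma}

\begin{proof}
Identify each $\beta_j$ to one vertex, and the remaining boundary vertices to a vertex $\beta_0$. Consider the square matrix whose columns are indexed by $\Omega\cup\{\beta_1,\dots,\beta_k\}$ and whose rows are the rows $v\in\Omega$ of $\Delta$ followed by the $\ell_c$. By the Schur complement formula its determinant is $Z\det(\ell_{c_i}(h_{\beta_j}))$.

For each vertex $v$ of $\sigma$ add to the row $v$ the rows $\ell_c$ of its sectors. The result is the coordinate vector of $v$, so we may delete this row and the column $v$. Up to the signs of the rows $\ell_c$, what remains is the Laplacian of $\cN_\sigma$ without the rows $\beta_0,\dots,\beta_k$ and the columns $\beta_0,c_1,\dots,c_k$. Apply Theorem~\ref{chaiken}. Disjoint paths across an annulus preserve the cyclic order, so each $s_F$ is a cyclic shift. It is even because $k$ is odd.
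\end{proof}

A set of gaps $I=\{i_1<\dots<i_k\}$ divides the boundary into $k$ intervals $\beta(I)$, and we put $p_\sigma(I)=p_\sigma(\beta(I))$. We now write these numbers as the maximal minors of a matrix. Let $g_i=h_{\{b_1,\dots,b_i\}}$, and for a functional $\lambda$ with $\lambda(1)=0$ put $r(\lambda)=(\lambda(g_1),\dots,\lambda(g_w))\in\R^w$.

Build $\sigma$ from a single edge by attaching pendant edges one at a time. The first edge has one source, whose functional on harmonic functions is the evaluation at a vertex $v_0$. Suppose that an edge $\eta$ is attached at a node $z$, and let $\eta'$ be an earlier edge at $z$. If $z$ is a face, put $\lambda(u)=u(v)-u(v')$, where $v,v'$ are the other ends of $\eta,\eta'$. If $z$ is a vertex, put $\lambda(u)=\sum P(e)(u(e^+)-u(z))$, the sum being over the edges leaving $z$ in the angle from $\eta'$ to $\eta$.

In both cases the new functionals $\ell_c$ are obtained from the old ones and $\lambda$ by a linear change of determinant $\pm1$. In the second case this is because the angle consists of some old sectors and one of the two new ones. Hence the $\ell_c$ may be replaced by the evaluation at $v_0$ and functionals $\lambda_2,\dots,\lambda_k$ which vanish on constants. The functions $h_{\beta_j}$, for $\beta=\beta(I)$, may be replaced by $1$ and the differences $g_{i_{j+1}}-g_{i_j}$. We obtain the following.

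\begin{lemma}\label{plucker}
The determinants $\det(\ell_{c_i}(h_{\beta_j}))$, $\beta=\beta(I)$, are the coordinates of the decomposable vector
\[
p_\sigma=\pm\,\mathbf 1\wedge r(\lambda_2)\wedge\dots\wedge r(\lambda_k)\in\textstyle\bigwedge^k\R^w,\qquad \mathbf 1=(1,\dots,1).
\]
If a pendant edge $\eta$ is attached at a node of an edge $\eta'\in\sigma$, then $p_{\sigma+\eta}=\pm p_\sigma\wedge r$, where $r$ depends only on $\eta$ and $\eta'$.
\end{lemma}

For odd $k$ we choose the sign so that the coordinates of $p_\sigma$ are the numbers $p_\sigma(I)$. If it is non-zero, $p_\sigma$ then represents a point of $\mathrm{Gr}_{\geq0}(k,w)$.

\subsection{Exchange inequality}

\begin{theorem}\label{exchange}
Let $\sigma,\tau$ be slits without common nodes, both of odd size $k$, and let $I,I'$ cross. Then
\[
p_\sigma(I)\,p_\tau(I')\leq\sum_{i\in I\setminus I',\ i'\in I'\setminus I}p_\sigma(I-i+i')\,p_\tau(I'-i'+i).
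\]
If $|I\setminus I'|=2$, the left side may be replaced by $p_\sigma(I)p_\tau(I')+p_\sigma(I')p_\tau(I)$.
\end{theorem}

We first adapt the Temperley bijection of \cite{KPW}. Let $\Gamma_\sigma$ be the bipartite graph whose white vertices are the edges of $\cN_\sigma$ and whose black vertices are the interior vertices and the faces, each node of $\sigma$ being replaced by its sectors. An edge is joined to each of its interior ends $v$ with weight $P(e)$, where $e$ is its orientation out of $v$. It is joined to the black vertices on its two sides with weight $1$. The graph $\Gamma_\sigma$ is drawn in the cut disk, with the sectors on the boundary of the hole and the gaps on the circle.

\begin{lemma}\label{temperley}
The total weight of the perfect matchings of $\Gamma_\sigma-I$ is $Zp_\sigma(I)$.
\end{lemma}

\begin{proof}
Put a new vertex $s$ in the hole and join it to the $k$ sources. Contract each interval of $\beta(I)$ along the circle to a vertex $\beta_j$. We get a connected graph $\widehat\cN$ on the sphere. Its faces are the faces and face sectors not in $I$, together with one face $f_0$ which contains the gaps of $I$ and is incident to every $\beta_j$.

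A forest counted by $p_\sigma(I)$ forms, together with the star of $s$, a spanning tree of $\widehat\cN$. The other edges form a spanning tree of the dual graph. Orienting it towards $f_0$ is the only way to extend the forest to a perfect matching.

Conversely, take a perfect matching. Let $F$ be the set of edges matched to vertices and $F^*$ the set of edges matched to faces. Suppose that $F^*$ contains a dual cycle. Its edges are then matched to its faces, so it avoids $f_0$. Let $V,E,\Phi$ be the numbers of vertices, edges and faces of $\widehat\cN$ lying entirely on the side of the cycle away from $f_0$. Euler's formula gives $V-E+\Phi=1$. Apart from $s$ and its star, these cells are matched among themselves. Hence $V+\Phi=E$ if $s$ is on the other side, and $V-1+\Phi=E-k$ otherwise. Both are impossible.

So $F^*$ has no cycle, and $F$ together with the star is connected. It has one edge fewer than $\widehat\cN$ has vertices, so it is a spanning tree. Therefore $F$ is a forest, and each of its $k$ trees contains exactly one source.
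\end{proof}

\begin{proof}[Proof of Theorem~\ref{exchange}]
Let $M$ and $M'$ be perfect matchings of $\Gamma_\sigma-I$ and $\Gamma_\tau-I'$. Draw both in the disk cut along $\sigma$ and $\tau$. There $M$ covers every vertex except the gaps of $I$ and some sectors of $\tau$. Likewise $M'$ covers every vertex except the gaps of $I'$ and some sectors of $\sigma$. The symmetric difference of $M$ and $M'$ consists of disjoint cycles and paths, and all ends of the paths are black. By parity, a path starting in $I\setminus I'$ ends in $I'\setminus I$ or at a sector of $\sigma$. A path starting in $I'\setminus I$ ends in $I\setminus I'$ or at a sector of $\tau$.

Let $a,b,c,d$ be as in the definition of crossing, and suppose that no path joins two gaps. Then the paths from $a$ and $c$ can be joined through the hole of $\sigma$, and those from $b$ and $d$ through the hole of $\tau$. This gives two disjoint arcs with interlacing ends in a disk, which is impossible.

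So some path joins two gaps. Among such paths take the one containing the smallest gap, and exchange $M$ and $M'$ along it. The set of sectors covered by each matching does not change. We obtain perfect matchings of $\Gamma_\sigma-(I-i+i')$ and $\Gamma_\tau-(I'-i'+i)$ with the same product of weights. The operation is an involution, hence injective, and Lemma~\ref{temperley} gives the first claim. If $|I\setminus I'|=2$, the same involution sends the pairs counted by $p_\sigma(I')p_\tau(I)$ into the same four terms.
\end{proof}

\section{Arm probabilities}\label{sec:arms}

In this section we show that, up to bounded factors, the vector $p_\sigma$ depends only on the size and the location of the slit. Fix an odd number $n=2m+1\geq3$ and an integer $L$. Positive constants $c,C$, and those implied by $\asymp$, depend only on $n$ and $L$.

\begin{definition}
A \emph{frame} in a circular or plane network is a pair $X\subset Y$ of non-empty sets of interior vertices such that
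\begin{itemize}
\item $|Y|\leq L$, and $P(e)\geq1/L$ whenever $e^-\in Y$;
\item $Y\setminus X$ contains $n$ disjoint connected sets, the \emph{rings}, each of which meets every path from $X$ to the complement of $Y$.
\end{itemize}
A slit $\sigma$ with $|\sigma|\leq n$ is \emph{linked} in the frame if
\begin{itemize}
\item $X$ contains all vertices on the faces of $\sigma$ and all neighbours of the vertices of $\sigma$;
\item the cut graph contains $|\sigma|$ disjoint paths from the sources to the complement of $Y$.
\end{itemize}
\end{definition}

Fix a frame in a circular network. Let $q(\beta)$ be the probability that each $\beta_j$ contains the root of some vertex of $X$.

\begin{lemma}\label{harnack}
If $\sigma$ is linked and has odd size $k$, then $c\,q(\beta)\leq p_\sigma(\beta)\leq q(\beta)$.
\end{lemma}

\begin{proof}
Each $\ell_c$ is a combination of evaluations on $X$, with non-negative coefficients of sum at most one. So the upper bound follows from Lemma~\ref{positive} and \eqref{eq:minor}.

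Let $F$ be a forest counted by $q(\beta)$. It contains disjoint oriented paths $P_1,\dots,P_k$ from $X$ to $\beta_1,\dots,\beta_k$, each meeting $X$ only in its first vertex. Identify each $\beta_j$ to a vertex. Consider the oriented subgraph of $\cN_\sigma$ formed by the edges of these paths and all edges leaving the vertices that lie over $Y$. A set of fewer than $k$ vertices misses one of the linking paths of $\sigma$, one of the rings, and one of the $P_j$. Following the first to the ring, the ring to $P_j$, and $P_j$ to its end, we get from a source to $\beta_j$. By Menger's theorem the subgraph contains $k$ disjoint oriented paths from the sources to the $\beta_j$.

Let each vertex on these paths choose the next edge of its path, and let every other vertex keep its edge of $F$. The result is a forest $F'$ counted by $p_\sigma(\beta)$ which agrees with $F$ outside $Y$. We have $\operatorname{wt}(F')\geq L^{-L-n}\operatorname{wt}(F)$, and at most $L^L$ forests $F$ give the same $F'$.
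\end{proof}

Define the $k$-\emph{arm probability} $\pi_k$ as the probability that the vertices of $X$ have at least $k$ different roots. Thus $\pi_1=1$. Put also
\[
D_k=\max_{A\subset X,\ |A|=k}\ \sum_{U\subset\partial\cN,\ |U|=k}\bigl|\det(h_b(a))_{a\in A,\,b\in U}\bigr|.
\]

\begin{lemma}\label{norm}
If $\sigma$ is linked and has odd size $k$, then $\max_Ip_\sigma(I)\asymp\pi_k\asymp D_k$.
\end{lemma}

\begin{proof}
Regard a set $U$ of $k$ boundary vertices as a list of one-point intervals, and let $\Sigma=\sum_Up_\sigma(U)$. By \eqref{eq:minor} and Lemma~\ref{harnack},
\[
\Sigma\leq D_k\leq\pi_k\leq\sum_Uq(U)\leq C\Sigma,\qquad p_\sigma(I)\leq\pi_k.
\]
It remains to prove that $\Sigma\leq C\max_Ip_\sigma(I)$, and we may assume $\Sigma>0$.

Let $z_i=(\ell_c(h_{b_i}))_c\in\R^k$, and let $K$ be the convex hull of the partial sums $z_1+\dots+z_i$, $0\leq i\leq w$. By Lemma~\ref{positive} and Theorem~\ref{gk}, for any linear form $\xi$ the sequence $\xi(z_i)$ changes sign at most $k-1$ times. Hence $\sum_i|\xi(z_i)|\leq k\max_{K-K}\xi$. This means that the zonotope $\sum_i[-z_i,z_i]$, whose volume is $2^k\Sigma$, lies in $k(K-K)$.

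The volume of $K-K$ is at most $C$ times the largest volume of a simplex with vertices among the partial sums. Such a simplex has volume $p_\sigma(\beta)/k!$, where $\beta$ consists of $k$ consecutive intervals. Extending the last interval until the whole boundary is covered does not decrease $p_\sigma(\beta)$, and turns it into some $p_\sigma(I)$.
\end{proof}

The next lemma relates the numbers $D_k$ to the growth of harmonic functions.

\begin{lemma}\label{slow}
Suppose that there is an $n$-dimensional space of harmonic functions on $\cN$ all of which satisfy $\max_{\partial\cN}|u|\leq M\max_X|u|$. Then $D_k\leq nMD_{k+1}$ for $1\leq k<n$.
\end{lemma}

\begin{proof}
Let $A$ attain $D_k$. The space contains a non-zero function $u$ which vanishes on $A$. Normalise it so that $\max_X|u|=u(a)=1$ for some $a\in X$. Append the column $u=\sum_bu(b)h_b$ to the matrix $(h_b(a'))$ with rows $a'\in A+a$ and columns $b\in U$. Expanding the determinant in two ways, we see that the minor on $(A,U)$ is at most $M$ times the sum of the minors on $(A+a,U+b)$, in absolute value. Now sum over $U$.
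\end{proof}

Finally we need to know that slits in different frames carry different functionals. For a set of gaps $J$ let $W_J$ be the span of the functions $h_{\beta_j}$, $\beta=\beta(J)$. Two frames are \emph{disjoint} if their sets $Y$ are disjoint.

\begin{lemma}\label{rank}
Let $3\leq k\leq n-2$, and let $\sigma,\tau$ be slits of size $k-1$ which are linked in two disjoint frames. Let $|J|=k+2$, and assume that $q(\beta(J))>0$ for both frames. Then, for all $P$ outside a proper algebraic subset, the functionals $\ell_c$ of $\sigma$ and $\tau$ together have rank at least $k+1$ on $W_J$.
\end{lemma}

\begin{proof}
Cut along both slits and identify each $\beta_j$ to a vertex. Let $S$ be a set of at most $k$ vertices of the resulting graph. One of the two frames, say that of $\sigma$, contains at most $k/2<k-1$ of them. So $S$ misses one of the linking paths of $\sigma$ inside this frame, and one of its rings. There are $k+2$ disjoint paths in $\cN$ from its set $X$ to the $\beta_j$, and one of them misses the image of $S$. Concatenate as in Lemma~\ref{harnack}, and keep the part which follows the last visit to a vertex of $\sigma$ or $\tau$. This is a path from a source to some $\beta_j$ which avoids $S$.

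By Menger's theorem there are $k+1$ disjoint paths from sources to the $\beta_j$, each containing only one source. Let the relative weight of the edge of the path tend to one at every vertex of these paths. For their starting points $c$ and their ends $\beta_j$, the matrix $\ell_c(h_{\beta_j})/\ell_c(1)$ tends to a permutation matrix. Its determinant is therefore a non-zero rational function of $P$.
\end{proof}

\section{Packing inequality}\label{sec:packing}

In this section we prove the inequality on which the upper bound rests.

\begin{definition}
Let $T$ be a slit consisting of a path $\gamma_{-n},\dots,\gamma_n$, where $\gamma_0$ is a face, and one more edge $\eta_0$ at $\gamma_0$. Write $\gamma[i,j]$ for a subpath and $T[i,j]=\gamma[i,j]+\eta_0$. A slit is \emph{admissible} if it is contained in some $T[i,j]$ with $i<0<j$ and $|T[i,j]|=n$. A \emph{window} is a frame together with a slit $T$ of this form, such that all admissible slits are linked.
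\end{definition}

\begin{theorem}\label{packing}
Let $x$ run over a family of disjoint windows in a circular network with $w$ boundary vertices. Then $\sum_x\pi_3(x)\leq Cw$. For every $\varepsilon>0$ and every odd $k$ with $3\leq k\leq n-2$,
\[
\sum_x\frac{\pi_{k+2}(x)\,\pi_{k-2}(x)}{\pi_k(x)^2}\leq C_\varepsilon w^{1+\varepsilon}.
\]
Terms with $\pi_{k+2}(x)=0$ are omitted, and $C_\varepsilon$ depends only on $n,L,\varepsilon$.
\end{theorem}

We first treat one set $J$ of $k+2$ gaps at a time. Both sides of the inequality are continuous in $P$. After doubling $L$ we may therefore assume that $P$ avoids the finitely many algebraic sets of Lemma~\ref{rank}. Write $k=2j+1$, and let $p_x$ be the vector of the slit $T[-j-1,j+1]$ of the window $x$. This slit has size $k+2$.

\begin{proposition}\label{fixedJ}
Let $\theta\geq1$. The sum in Theorem~\ref{packing}, restricted to the windows with $\theta p_x(J)\geq\max_Ip_x(I)>0$, is at most $C\theta^{3n}$.
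\end{proposition}

\begin{proof}
Let $\bar p_\sigma\in\bigwedge\R^J$ be obtained from $p_\sigma$ by keeping only the columns in $J$. We use Euclidean norms.

1. For an admissible slit $\sigma$ of odd size $l\leq k+2$ in one of our windows,
\begin{equation}\label{eq:restricted}
c\,\theta^{-n}\pi_l\leq\|\bar p_\sigma\|\leq C\pi_l.
\end{equation}
By Lemma~\ref{harnack} it is enough to check this for $\sigma\subset T[-j-1,j+1]$. By Lemma~\ref{plucker}, $p_\sigma$ is then the product of $l$ rows of a matrix representing $p_x$. By Cramer's rule each column of this matrix is a combination of the columns in $J$, with coefficients at most $\theta$ in absolute value. Hence $\max_Ip_\sigma(I)\leq C\theta^l\|\bar p_\sigma\|$, and Lemma~\ref{norm} gives \eqref{eq:restricted}.

2. We choose a triangle in each window. The paths $\gamma[-j,j]$ and $\gamma[-j+1,j+1]$ have size $k-1$. Their intersection has size $k-2$ and their union has size $k$. For a decomposable vector $p$ we have $\|p\wedge r\|\,\|p\wedge r'\|\geq\|p\|\,\|p\wedge r\wedge r'\|$. So one of the two paths, call it $\rho$, satisfies
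\[
\|\bar p_\rho\|^2\geq c\,\theta^{-2n}\pi_k\pi_{k-2}.
\]
Let $\sigma_1,\sigma_2,\sigma_3$ be obtained from $\rho$ by attaching the next edge of $\gamma$ at one end, the next edge at the other end, and $\eta_0$. Their union $\tau$ is an admissible slit of size $k+2$. By Lemma~\ref{plucker}, $\bar p_{\sigma_i}=\bar p_\rho\wedge r_i$ and $\bar p_\tau=\pm\bar p_\rho\wedge r_1\wedge r_2\wedge r_3$ for some $r_i\in\R^J$. Therefore the parallelepiped spanned by the three vectors $\bar p_{\sigma_i}$ has volume
\begin{equation}\label{eq:volume}
\|\bar p_\rho\|^2\,\|\bar p_\tau\|\geq c\,\theta^{-3n}\pi_{k+2}\pi_k\pi_{k-2}.
\end{equation}

3. Let $*$ be the isometry of $\bigwedge\R^J$ which sends each basis vector $e_I$ to $e_{J\setminus I}$. On subspaces it acts by taking the orthogonal complement and changing the sign of every second coordinate, so it reverses inclusions. Thus $*\bar p_\rho$ represents a three-dimensional space $V_x\subset\R^J$, and the vectors $*\bar p_{\sigma_i}$ form a basis of $\bigwedge^2V_x$. Let $K_x\subset\bigwedge^2V_x$ be the cone of their combinations with strictly positive coefficients.

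Let $x\neq y$, and let $\xi$ and $\xi'$ be generators of $K_x$ and $K_y$. For $a<b<c<d$ in $J$,
\[
(\xi\wedge\xi')_{abcd}=\xi_{ab}\xi'_{cd}+\xi_{cd}\xi'_{ab}+\xi_{ad}\xi'_{bc}+\xi_{bc}\xi'_{ad}-\xi_{ac}\xi'_{bd}-\xi_{bd}\xi'_{ac}.
\]
This is non-negative by Theorem~\ref{exchange}, applied to $J\setminus\{a,c\}$ and $J\setminus\{b,d\}$.

Moreover $V_x\neq V_y$. Indeed, a functional $\lambda$ with $\lambda(1)=0$ is determined on $W_J$ by the restriction of $r(\lambda)$ to $J$ modulo $\mathbf 1$. If $V_x=V_y$, the functionals $\lambda_2,\dots,\lambda_{k-1}$ of the two slits $\rho$ would together have rank at most $k-2$ on $W_J$. Adding the two evaluations would give rank at most $k$, contrary to Lemma~\ref{rank}.

Since $V_x\neq V_y$, some plane in $V_x$ meets some plane in $V_y$ only in zero. So one of the nine products of generators is non-zero. We conclude that for all $\xi\in K_x$ and $\xi'\in K_y$ the vector $\xi\wedge\xi'$ is non-zero and has non-negative coordinates.

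4. Fix a Vandermonde matrix $A\colon\R^J\to\R^4$ with positive maximal minors, depending only on $k$. We denote its exterior powers by the same letter. By the previous step,
\begin{equation}\label{eq:mutual}
A\xi\wedge A\xi'>0\qquad(\xi\in K_x,\ \xi'\in K_y,\ x\neq y).
\end{equation}
The space $V_x$ lies in the four-dimensional space represented by $*\bar p_{\gamma[-j+1,j]}$, which has non-negative Pl\"ucker coordinates. By the Cauchy--Binet formula $A$ multiplies volumes on that space by at least $c$. Hence $A$ is bi-Lipschitz on $V_x$, with constants depending only on $k$.

Decompose $\bigwedge^2\R^4$ into its self-dual and anti-self-dual parts, both isomorphic to $\R^3$. Then $\omega\wedge\omega'=\langle\omega_+,\omega'_+\rangle-\langle\omega_-,\omega'_-\rangle$, and $\|\omega_+\|=\|\omega_-\|$ for decomposable $\omega$. All elements of $\bigwedge^2V_x$ are decomposable. So $\xi\mapsto(A\xi)_-$ is a bi-Lipschitz linear isomorphism from $\bigwedge^2V_x$ to $\R^3$. If $\omega,\omega'$ are decomposable and $\omega_-=\omega'_-$, then $\omega\wedge\omega'\leq0$ by the Cauchy--Schwarz inequality. By \eqref{eq:mutual} the cones $(AK_x)_-\subset\R^3$ are therefore pairwise disjoint.

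By \eqref{eq:restricted} the generators of $K_x$ have length at most $C\pi_k$. Together with \eqref{eq:volume} this shows that $(AK_x)_-$ meets the unit ball in a set of volume at least $c\,\theta^{-3n}\pi_{k+2}\pi_{k-2}/\pi_k^2$. Summing over $x$ proves the proposition.
\end{proof}

There are about $w^{k+2}$ sets $J$. The exchange inequality allows us to use only $O(w)$ of them.

\begin{proof}[Proof of Theorem~\ref{packing}]
Let $t_1,\dots,t_w\geq1$ be independent random variables with tails $\mathbb P(t_i>s)=s^{-\alpha}$, where $\alpha=3n^2/\varepsilon$. Put $t^I=\prod_{i\in I}t_i$ and $\mu=(2w)^{1/\alpha}$. Call $J$ \emph{dominant} for the window $x$ if $p_x(J)t^J>n\,p_x(I)t^I$ for all $I\neq J$.

Fix $x$ with $p_x\neq0$. Let $E_J$ be the event that $J$ is the unique maximiser of $p_x(I)t^I$ and that $\max_it_i\leq\mu$. The probabilities of the $E_J$ add up to at least $1/2$. Multiplication of the coordinates $t_i$, $i\in J$, by $n$ maps $E_J$ onto an event of probability $n^{-(k+2)\alpha}\mathbb P(E_J)$, on which $J$ is dominant. These new events are disjoint. So with probability at least $n^{-n\alpha}/2$ the window $x$ has a dominant set and $\max_it_i\leq n\mu$.

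Suppose that $J$ and $J'$ are dominant for two windows and cross. Multiply the first inequality of Theorem~\ref{exchange} by $t^Jt^{J'}$. The right side has at most $n^2$ terms, each less than $n^{-2}$ times the left side, which is a contradiction. By Theorem~\ref{ops} there are thus at most $nw$ dominant sets.

If $\max_it_i\leq n\mu$, the windows with dominant set $J$ satisfy the hypothesis of Proposition~\ref{fixedJ} with $\theta=(n\mu)^n$. On this event the sum over all windows which have a dominant set is at most $Cw(n\mu)^{3n^2}\leq C_\varepsilon w^{1+\varepsilon}$. Taking the expectation proves the second inequality.

For the first inequality consider the star $T[-1,1]$. By Example~\ref{star} and the proof of Lemma~\ref{norm}, its three vertices have different roots with probability at least $c\,\pi_3$. Suppose that in a given forest this happens for $N\geq1$ windows. Place a vertex in each of their faces $\gamma_0$ and join it to the three vertices. Contract each tree to its root, and join all $w$ roots to a new vertex outside the disk. The result is a simple planar bipartite graph, so $3N+w\leq2(N+w+1)-4$. Hence $N\leq w$, and we take the expectation.
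\end{proof}

\begin{corollary}\label{count}
In a circular network with $w$ boundary vertices, a family of disjoint windows each satisfying the hypothesis of Lemma~\ref{slow} has at most $C_\varepsilon w^{1+\varepsilon}M^{2/m}$ members. It is empty if $w<n$.
\end{corollary}

\begin{proof}
The product of $\pi_3$ and the $m-1$ ratios in Theorem~\ref{packing} equals $\pi_n/\pi_{n-2}$. By Lemmas~\ref{norm} and~\ref{slow} this is at least $cM^{-2}$. So for each window the sum of these $m$ numbers is at least $cM^{-2/m}$, and Theorem~\ref{packing} gives the bound. The last claim holds because the harmonic functions on $\cN$ form a space of dimension $w$.
\end{proof}

\section{Harmonic functions of polynomial growth}\label{sec:main}

We can now prove the upper bound.

\begin{theorem}\label{main}
In every planar environment, almost surely $\dim\cH^d\leq2\lfloor2d\rfloor+2$ for all $d\geq0$.
\end{theorem}

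\subsection{Existence of windows}

\begin{lemma}\label{window}
Let $\cH$ be an $n$-dimensional space of harmonic functions on a plane network $G$. Then for some $L$ there is a window in $G$ such that the restriction of $\cH$ to $X$ is injective.
\end{lemma}

\begin{proof}
Choose a finite connected set $X_0$ on which the restriction is injective. If a finite set meets every infinite path starting in $X_0$, then by the maximum principle a harmonic function vanishing on it vanishes on $X_0$. Hence
\begin{itemize}
\item[(a)] no set of fewer than $n$ vertices separates $X_0$ from infinity.
\end{itemize}

Take an infinite geodesic $\gamma$ of the radial graph starting at a vertex $a\in X_0$. Number its nodes so that $\gamma_0$ is a face and the nodes $\gamma_i$, $i\geq-n$, are at distance more than $2n$ from $X_0$. Orient the squares counterclockwise. The difference of two paths with the same ends is the boundary of a unique finite integer combination of squares, and we call the sum of the coefficients its area. Replace $\gamma[-n,n]$ by a geodesic $\gamma'$ with the same ends which maximises the area of $\gamma[-n,n]-\gamma'$. The new path $\gamma$ is still a geodesic, and it is leftmost in the following sense:
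\begin{itemize}
\item[(b)] if $-n\leq i<j\leq n$ and $\gamma'$ is a geodesic from $\gamma_i$ to $\gamma_j$, then $\gamma[i,j]-\gamma'$ is not the boundary of a non-empty sum of squares.
\end{itemize}

Let $\eta_0$ be the edge at $\gamma_0$ which follows $\gamma_0\gamma_1$ counterclockwise. It is not the edge $\gamma_0\gamma_{-1}$, since otherwise the other two sides of the square between them would contradict (b). Suppose that $\eta_0$ is parallel to one of the two edges of $\gamma$ at $\gamma_0$. By (a) the resulting cycle of length two does not surround $a$, so the rest of $\gamma$ lies outside it. Its interior is then on the left of $\gamma$, which again contradicts (b). Thus $T=\gamma[-n,n]+\eta_0$ is a tree, and the free end of $\eta_0$ is not on $\gamma$.

Let $X\supset X_0$ be a finite set containing the vertices on the faces of $T$ and the neighbours of the vertices of $T$. Put $Y_0=X$. Given $Y_s$, let $O_s$ be the infinite component of $G-Y_s$. Choose as a ring a finite connected subset of $O_s$ which contains all vertices of $O_s$ adjacent to $Y_s$. Let $Y_{s+1}$ be the union of this ring and the complement of $O_s$. With $Y=Y_n$ and $L$ large we get a frame.

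Removing a leaf from a linked slit either removes a source or merges two sources, so the smaller slit is linked. It remains to show that $\sigma=T[i,j]$ is linked when $i<0<j$ and $j-i+1=n$. Suppose not. By Menger's theorem a set $S$ of at most $n-1$ vertices separates the sources from infinity in $G_\sigma$. Let $O$ be the infinite component of $G_\sigma-S$. Consider the union of the hole and of the finitely many squares whose edge has no end in $O$. Every radial edge on its boundary has an end in $S$. So this boundary contains a simple cycle $\zeta$ which surrounds the hole and has length at most $2|S|\leq2(j-i)$.

The cycle $\zeta$ passes through some $\gamma_t$ with $t\geq j$, and hence avoids $X_0$. It also passes through some $\gamma_s$ with $s\leq i$, for otherwise it would surround $X_0$, contrary to (a). Each of its two arcs between $\gamma_s$ and $\gamma_t$ has length at least $t-s$. It follows that $s=i$, $t=j$, and both arcs become geodesics of $Q$ when the hole is closed. A chord of the hole from $\gamma_i$ to $\gamma_j$ divides the interior of $\zeta$ in two. By (b) the left part contains no square. So the left arc of $\zeta$ is the left side of the hole. But this side runs along $\eta_0$ twice and has length $j-i+2$, a contradiction.
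\end{proof}

\subsection{Proof of the upper bound}

Suppose that $\dim\cH^d\geq n=2m+1\geq3$ with positive probability. We will show that $m\leq2d$. Applied to all $m$ and all rational $d$, this proves Theorem~\ref{main}.

Call a vertex $x$ \emph{good} if $|B_{2L}(x)|\leq L'$ and there are a window with $Y\subset B_L(x)$ and an $n$-dimensional space of harmonic functions, all of which satisfy
\[
\max_{B_r(x)}|u|\leq Lr^d\max_X|u|\qquad\text{for all }r\geq1.
\]
By Lemma~\ref{window} we can choose $L$ and then $L'$ so that the root is good with probability $\delta>0$. From now on constants may depend also on $L'$ and $d$.

Fix a large $R$. In each of the finite networks converging to $G$, let $S$ be the union of the two sets given by Theorem~\ref{separators}. For a component $K$ of the complement of $S$, let $w(K)$ be the number of its neighbours in $S$. Contract the components with $w(K)\geq3$ and apply Euler's formula to the resulting bipartite graph. This shows that the sum of their $w(K)$ is at most $6|S|$.

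Passing to a subsequential local limit, we obtain a unimodular triple $(G,S,o)$. Every component $K$ of $G-S$ has at most $R^2$ vertices, at mutual distances at most $R$. Writing $K_o$ for the component of the root, we have
\begin{equation}\label{eq:density}
\mathbb P(o\in S)\leq\frac CR,\qquad
\mathbb E\left[\frac{w(K_o)}{|K_o|};\ o\notin S,\ w(K_o)\geq3\right]\leq\frac CR.
\end{equation}

Fix a component $K$. Remove $K$ and its neighbours from $G$, and let $O$ be the infinite component of what remains. Let $\partial$ be the set of those neighbours of $K$ which are adjacent to $O$, and let $\Omega$ be the component of $G-\partial$ containing $K$. It is disjoint from $O$, hence finite. Consider the graph formed by the edges with an end in $\Omega$. All vertices of $\partial$ lie on its unbounded face, because that face contains $O$. So it is a circular network with at most $w(K)$ boundary vertices, each within distance $R+1$ of every vertex of $K$.

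Let $g(K)$ be the number of good vertices of $K$ at distance more than $L$ from $S$. Their windows are windows of this circular network and satisfy the hypothesis of Lemma~\ref{slow} with $M=L(R+1)^d$. At least $g(K)/L'$ of these vertices can be chosen at mutual distances more than $2L$, and their windows are disjoint. By Corollary~\ref{count}, $g(K)=0$ if $w(K)<3$, and in any case
\[
g(K)\leq C_\varepsilon\,w(K)\,R^{2\varepsilon+2d/m}.
\]
Here we use the corollary when $w(K)\leq R^2$, and the bound $g(K)\leq R^2$ otherwise.

We apply the mass transport principle twice. The probability that $o$ is good and within distance $L$ of $S$ is at most $L'\,\mathbb P(o\in S)$. The probability that $o$ is good and farther from $S$ equals $\mathbb E[g(K_o)/|K_o|;\ o\notin S]$. By \eqref{eq:density},
\[
\delta\leq C_\varepsilon R^{2\varepsilon+2d/m-1}.
\]
Letting $R\to\infty$ and then $\varepsilon\to0$ gives $m\leq2d$. Theorem~\ref{main} is proved. \qed

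\section{Sharpness of the bound}\label{sec:sharp}

In this section we show that the coefficient of $d$ in Theorem~\ref{main} cannot be lowered.

\begin{theorem}\label{sharp}
For every integer $m\geq1$ and every $d>m/2$ there is a reversible planar environment of bounded degree in which almost surely $\dim\cH^d\geq2m+1$.
\end{theorem}

For instance, we can have $\dim\cH^2\geq7$, while the Euclidean value is $5$. The environment is built by nesting copies of a single circular network, which we construct first. As before $n=2m+1$.

\begin{lemma}\label{gadget}
Let $0<\varepsilon<1$. For all large $R$ there is a circular network $\cN$ with unit conductances and boundary vertices $\beta_1,\dots,\beta_n$ which has the following property. It contains at least $cR^{2-2\varepsilon}$ marked faces, each with interior vertices $a_1,\dots,a_n$ in cyclic order on it, such that the matrix $H=(h_{\beta_j}(a_i))$ satisfies $\|H^{-1}\|\leq CR^m$. The constants depend only on $n$ and $\varepsilon$.
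\end{lemma}

\begin{proof}
Let $\Lambda$ be obtained from $\Z^2$ by deleting the vertices in the open squares $(0,2n)^2+6ny$, $y\in\Z^2$. As in \cite{KP}, $\Lambda$ carries $n$ independent harmonic functions of growth $O(r^m)$. To see this, look for functions which are polynomials in $y$ of degree at most $m$ on each orbit of the translations. The symmetric Laplacian acts on them by a matrix of power series in $\partial/\partial y_1,\partial/\partial y_2$. Its constant term is the Laplacian of a finite connected graph, so all orbits but one can be eliminated. The remaining scalar series is even and has no constant term. It lowers degrees by at least two, so its kernel has dimension at least $\binom{m+2}2-\binom m2=n$.

The vertices $a_i=(2n,i)$, $1\leq i\leq n$, lie on one face. They start disjoint infinite paths, which go right to $(3n+1-i,i)$ and then up. Choose a frame as in Lemma~\ref{window}, so that the star joining the face to the $a_i$ is linked and the $n$ functions are independent on $X$.

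Take as the interior of a circular network the vertices of $\Lambda$ in $[-6nR-2n,6nR+4n]^2$, and as its boundary their outer neighbours. For $|y|\leq R/2$ the translate of the frame by $6ny$ satisfies the hypothesis of Lemma~\ref{slow} with $M=CR^m$. Therefore
\[
R^{-C}\leq D_{n-1}(y)\leq1,\qquad D_n(y)\geq cR^{-m}D_{n-1}(y).
\]
Start at $y=0$ and, while it is possible, move by at most $R^{1-\varepsilon}$ so as to more than double $D_{n-1}$. After $O(\log R)$ moves we reach a point $x$ such that $D_{n-1}(y)\leq2D_{n-1}(x)$ on the disk $|y-x|\leq R^{1-\varepsilon}$. By Lemma~\ref{norm} the boundary can be divided into intervals $\beta_1,\dots,\beta_n$ so that the matrices $H_y=(h_{\beta_j}(a_i+6ny))$ satisfy $|\det H_x|\geq cD_n(x)$.

The difference of a harmonic function along a period of $\Lambda$ is again harmonic. Applying the Caccioppoli inequality $s$ times, we find that the differences of order $s$ of the entries of $H_y$ are at most $C_sR^{1-s}$. By Newton's formula, on our disk $\det H_y$ is within $C_sR^{1-\varepsilon s}$ of a polynomial in $y$ of degree at most $ns$. Fix $s$ so large that this error is $o(D_n(x))$. A polynomial of bounded degree is at least half of its maximum, in absolute value, on a fixed proportion of the lattice points of a large disk. Hence $|\det H_y|\geq cD_n(x)$ for at least $cR^{2-2\varepsilon}$ points $y$ of the disk.

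The minors of order $n-1$ of $H_y$ are at most $D_{n-1}(y)\leq2D_{n-1}(x)$. So $\|H_y^{-1}\|\leq CR^m$ at these points. It remains to contract each interval $\beta_j$ to a vertex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $b$ be the number of marked faces of $\cN$, put $l_s=\lceil(b/2)^s\rceil$, and let $\delta>0$ be small. Let $K_0=\cN$ and $c_0=1$. To build $K_{s+1}$, take a new copy of $\cN$ with all conductances equal to $c_{s+1}=c_s\delta^{-l_s-1}$, and place a copy of $K_s$ in each marked face. Join the boundary vertices of this copy of $K_s$ to $a_1,\dots,a_n$ by disjoint paths of length $l_s$, with conductances $c_s\delta^{-1},\dots,c_s\delta^{-l_s}$ in the outward direction. The boundary of $K_{s+1}$ is that of the new copy of $\cN$.

We have $b^s\leq|K_s|=O(b^s)$. The proportion of the vertices of any $K_t$ which lie in no copy of $K_s$, $s<t$, is $O(2^{-s})$. So the uniformly rooted networks $K_t$ converge locally. The limit $G$ is an increasing union $K_{s_0}\subset K_{s_0+1}\subset\cdots$ with $o\in K_{s_0}$, in which each term lies in a uniformly chosen marked face of the next. It is a reversible planar environment of bounded degree, and $B_{l_{s-1}}(o)\subset K_s$ for $s>s_0$.

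Start the random walk at the inner end of the path leading to $a_i$. With probability $1-O(\delta)$ it reaches $a_i$ before leaving the path. With probability $1-O(\delta)$ it then reaches the boundary of $K_{s+1}$ without entering any of the attached paths. The error terms depend on $\cN$ but not on $s$. Hence the values of a harmonic function on the boundary of $K_s$ are obtained from its values on the boundary of $K_{s+1}$ by a matrix $H+O(\delta)$. For small $\delta$ this matrix has an inverse of norm at most $2CR^m$.

It follows that arbitrary values on the $n$ boundary vertices of $K_{s_0}$ extend to a harmonic function $u$ on $G$, with $\max_{K_s}|u|=O((2CR^m)^s)$. This function belongs to $\cH^d$ as soon as
\[
d\geq\frac{\log(2CR^m)}{\log(b/2)}.
\]
Since $b\geq cR^{2-2\varepsilon}$ and $d>m/2$, this holds for small $\varepsilon$ and large $R$.
\end{proof}

\section{Applications}\label{sec:app}

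\subsection{Stationary environments on the square lattice}

\begin{corollary}
Let $P$ be random positive nearest neighbour transition probabilities on $\Z^2$ whose law is invariant under translations. Then almost surely $\dim\cH^d\leq2\lfloor2d\rfloor+2$ for all $d\geq0$.
\end{corollary}

\begin{proof}
Restrict $P$ to large boxes and renormalise it at their boundaries. By stationarity these networks converge locally to $(\Z^2,P,0)$, so Theorem~\ref{main} applies.
\end{proof}

\begin{remark}
For $d<1/2$ this bound is attained. In the elliptic ergodic environments of \cite{ZM}, \cite{Z} the walk escapes in each of two opposite directions with positive probability. The probability of one of these two events is then a non-constant bounded harmonic function.
\end{remark}

\subsection{Unimodular maps}

A unimodular network is \emph{hyperfinite} if it can be exhausted by an increasing sequence of unimodular percolations with finite clusters.

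\begin{corollary}
The bound of Theorem~\ref{main} holds for every hyperfinite unimodular plane network.
\end{corollary}

\begin{proof}
The cluster of the root, with renormalised transition probabilities, is a finite planar network in which the root is uniform. These networks converge locally to the given one.
\end{proof}

By \cite{AHNR} this covers the unimodular maps of the plane with finite expected degree and zero mean curvature, with any invariant choice of positive transition probabilities. The uniform infinite triangulation and quadrangulation \cite{AS}, \cite{Kr} are special cases, and for the latter the question of \cite{BDKY} has a positive answer with the bound $4d+2$.

\end{document}
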